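\documentclass[aps,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Weak Quantum Ergodicity of the Sawtooth Map for Every Irrational Kick}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the eigenstates of a classically ergodic system can obey Schnirelman's theorem and still be far from random vectors. Kaplan and Heller found numerical evidence for such weak quantum ergodicity in the ensemble-averaged inverse participation ratio of a kicked sawtooth map. We prove that it occurs for individual eigenstates, at every irrational kick strength. As the dimension $N$ grows, all but $o(N)$ eigenstates become uniformly distributed in phase space, while placing all but $o(1)$ of their probability on $o(N)$ momentum states. No parameter average is taken, and $N$ and the boundary phases are unrestricted. The localization comes from a singular spectrum of the limiting dynamics, produced by repeated trapping near periodic orbits together with the slow spreading of the momentum.
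\end{abstract}

\maketitle

\section{Introduction}

How much does classical ergodicity demand of a quantum eigenstate? The theorem of Schnirelman, Zelditch and Colin de Verdi\`ere \cite{QE} says that almost all eigenstates are uniform on classical scales. The random wave and random matrix conjectures \cite{RMT} ask for much more, namely Gaussian amplitudes on individual basis states.

Kaplan and Heller \cite{KH} proposed that some ergodic systems have the first property and lose the second completely in the classical limit. They called this \emph{weak quantum ergodicity}. Their examples were a tilted billiard and a kicked sawtooth map, in both of which the momentum was seen to spread only logarithmically in time. The quantum evidence was a numerical fit: averaged over an ensemble, the inverse participation ratio exceeded the random matrix value by a factor of order $\sqrt N/\log N$. Even if such a fit persists for all $N$, it leaves the typical eigenstate undetermined, because a small minority of states can dominate a second moment.

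The sawtooth map is a case of the triangle map of Casati and Prosen \cite{CP}, and its slow spreading has been examined numerically several times \cite{PZ,Horvat,DE}. Bogomolny and Schmit \cite{BS} linked bands of periodic orbits in rational polygons to superscars and to fractal momentum distributions, by asymptotic and numerical arguments. On the rigorous side, Schnirelman's theorem is known for quantized piecewise affine maps whenever they are ergodic \cite{PW}. A recent preprint \cite{OAI}, building on Forni and Moll \cite{FM}, proves classical and hence quantum ergodicity for irrational triangular billiards. These theorems concern classical scales only. Finer information is available for solvable models, such as skew translations \cite{MR} and point scatterers in integrable billiards \cite{KU}. We know of no earlier proof that the eigenstates of the sawtooth map are non-Gaussian, for any irrational kick.

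Here we prove that almost every eigenstate of this map is uniform on classical scales and yet occupies a vanishing fraction of the momentum states, for \emph{every} irrational kick.

The idea is as follows. A band of periodic orbits that is spread over $\lambda$ momenta and traps a state for $M$ periods raises its spectral density by a factor of about $M/\lambda$. At the $j$th dyadic time scale, a trapping of this depth has probability of order $1/M$. Slow spreading gives $\lambda\lesssim j$. Since $\sum 1/j$ diverges, almost every orbit should be trapped infinitely often with $M\gg\lambda$, and the spectrum should be singular.

We first define the model and state the theorem. Section~\ref{s:fail} reduces it to two properties of the limiting dynamics. Section~\ref{s:class} supplies the classical estimates, and Section~\ref{s:trap} turns the trapping argument into a proof. Throughout, $C$ and $c$ are positive constants which may change from line to line and do not depend on the large or small parameters.

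\section{Eigenstate Intensities in the Sawtooth Map}

\subsection{The model}

Write $e(x)=\exp(2\pi ix)$ and $\T=\mathbb R/\Z$. Let $G(x)=\operatorname{dist}(x,\Z)$ and $\sigma=G'$, so that $\sigma=1$ on $(0,\frac12)$ and $\sigma=-1$ on $(\frac12,1)$. Let $d(x)$ be the distance from $x$ to the singular set $S=\{0,\frac12\}$. Fix an irrational $a$. The classical map of $\T^2$ is
\begin{equation}\label{map}
F(x,p)=\bigl(x+p,\;p+a\sigma(x+p)\bigr).
\end{equation}
Its iterates have the form $F^t(x,p)=(x_t,p+k_ta)$. We call the integer $k_t$ the \emph{level}, and the sequence $(k_t)$ the \emph{itinerary}. For fixed $p$, the map induces a measure-preserving bijection of $\T\times\Z$,
\[
F_p(x,k)=(x',k+\sigma(x')),\qquad x'=x+p+ka .
\]

For Planck's constant $1/N$, the positions are $(i+\theta_2)/N$ and the momenta are $(m+\theta_1)/N$, with $0\le i,m<N$ and boundary phases $\theta_1,\theta_2\in[0,1)$. The momentum states are $\langle x|m\rangle=N^{-1/2}e((m+\theta_1)x)$, and the propagator is
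\begin{equation}
U_N=e\bigl(NaG(\hat x)\bigr)\,e\bigl(-N\hat p^2/2\bigr).
\end{equation}
This is the model of Ref.~\cite{KH} with unit kick period, the kinetic sign being the one that generates (\ref{map}). We have put the free flight first. Exchanging the two factors is a conjugation by a matrix diagonal in momentum. It leaves the momentum intensities unchanged, and only composes the observable with a shear in the proof of part (i) below. Trigonometric polynomials are quantized by $\Op(e(nx+lp))=e(n\hat x)e(l\hat p)$.

\subsection{Weak ergodicity without strong ergodicity}

For an orthonormal eigenbasis $\psi_1,\dots,\psi_N$ of $U_N$, put
\[
p_j^m=|\langle m|\psi_j\rangle|^2,\qquad P(j|j)=\sum_m(p_j^m)^2 .
\]
The time-averaged return probability $P(m|m)$ is at least $\sum_j(p_j^m)^2$. Strong ergodicity, in the terminology of Ref.~\cite{KH}, means that $Np_j^m$ follows the Porter--Thomas law. Almost all of the probability then sits on components with $Np_j^m$ of order one. In the sawtooth map, almost none of it does.

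\begin{theorem}\label{main}
Let $a$ be irrational. For each $N$ choose any boundary phases and any orthonormal eigenbasis. Then, as $N\to\infty$:

(i) for every trigonometric polynomial $\varphi$,
\[
\frac1N\sum_j\Bigl|\langle\psi_j|\Op(\varphi)|\psi_j\rangle-\int_{\T^2}\varphi\Bigr|^2\to0;
\]

(ii) for every $A<\infty$,
\[
\frac1N\sum_{j,m:\ Np_j^m\le A}p_j^m\to0 .
\]
\end{theorem}

Part (ii) remains true for some $A=A_N$ tending slowly to infinity. A state has at most $N/A_N$ components larger than $A_N/N$. By Markov's inequality, \emph{all but $o(N)$ eigenstates therefore carry probability $1-o(1)$ on at most $N/A_N$ momentum states}. Each of these eigenstates has $NP(j|j)\ge(1-o(1))A_N$. In particular $N\langle P(m|m)\rangle\to\infty$, where the average is over $m$ alone.

The fraction of pairs $(j,m)$ with $Np_j^m>\delta$ is at most $1/A+o(1)$, for any fixed $\delta,A>0$. Thus the distribution of $Np_j^m$, whose mean is one, converges to a point mass at zero.

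\section{Failure of Strong Ergodicity}\label{s:fail}

For a fixed number of kicks, a momentum state evolves by classical transport with phases. Given $\beta\in[0,1]$ and numbers $\gamma_k$ of modulus one, define a unitary operator on $L^2(\T\times\Z)$ by
\begin{equation}\label{W}
(Wf)\bigl(F_p(x,k)\bigr)=\gamma_k\,e\bigl(\beta G(x+p+ka)\bigr)f(x,k).
\end{equation}
We shall derive the theorem from two statements, which are proved in Sections~\ref{s:class} and~\ref{s:trap}.

\begin{proposition}\label{erg}
The map $F$ is ergodic.
\end{proposition}

\begin{proposition}\label{sing}
For almost every $p$, the operator $W$ has purely singular spectrum for all choices of $\beta$ and $(\gamma_k)$.
\end{proposition}

Fix $p\in(0,1)$ outside $\Z+a\Z$. Put $m=\lfloor Np\rfloor$, $Q=\lfloor Na\rfloor$, and let $p^{(k)}$ be the fractional part of $(m+\theta_1+kQ)/N$. Every sequence of dimensions has a subsequence along which
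\[
Na-Q\to\beta,\qquad e\bigl(-N(p^{(k)})^2/2\bigr)\to\gamma_k\quad\text{for all }k .
\]
Consider functions $f(x,k)$ that are piecewise continuous and vanish on all but finitely many levels. This class is preserved by $W^{\pm1}$. Define a vector $Jf\in\mathbb C^N$ by
\[
\langle x|Jf\rangle=N^{-1/2}\sum_kf(x,k)\,e\bigl((m+\theta_1+kQ)x\bigr).
\]
If $f_0$ is the indicator of level zero, then $Jf_0=|m\rangle$.

\begin{lemma}\label{semi}
Along such a subsequence, with $\tilde\varphi(x,k)=\varphi(x,p+ka)$,
\[
\langle Jf,Jg\rangle\to\langle f,g\rangle,\qquad
\|U_NJf-JWf\|\to0,\qquad
\|\Op(\varphi)Jf-J(\tilde\varphi f)\|\to0 .
\]
\end{lemma}

\emph{Proof.} Suppose first that $f=e(nx)$ on level $k$ and $f=0$ elsewhere. For large $N$, $Jf$ is a momentum state with momentum $p^{(k)}+n/N$. Distinct pairs $(n,k)$ eventually give orthogonal states, because $a$ is irrational. The free propagator multiplies $Jf$ by a number tending to $\gamma_ke(-n(p+ka))$, so in the limit it multiplies $f$ by $\gamma_k$ and translates it by $p+ka$. The operator $e(l\hat p)$ multiplies $Jf$ by a number tending to $e(l(p+ka))$.

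Riemann sums give $\limsup\|Jf\|\le\sum_k\|f(\cdot,k)\|_2$. Approximation by trigonometric polynomials therefore extends these statements to the whole class. Functions of $\hat x$ commute with $J$. Finally,
\[
e(NaG(x))=e(\sigma(x)Qx)\,e((Na-Q)G(x)),
\]
so the kick changes the level by $\sigma(x)$ and supplies the remaining phase in (\ref{W}). $\square$

\emph{Proof of Theorem~\ref{main}.} For (i), let $\varphi$ have mean zero and set $\bar A=T^{-1}\sum_{t=0}^{T-1}U_N^{-t}\Op(\varphi)U_N^t$. The quantity in (i) is at most
\[
\frac1N\operatorname{Tr}\bar A^\dagger\bar A=\int_0^1\bigl\|\bar A\,|\lfloor Np\rfloor\rangle\bigr\|^2dp .
\]
By Lemma~\ref{semi} and dominated convergence, this tends to $\|T^{-1}\sum_{t<T}\varphi\circ F^t\|_2^2$. That limit vanishes as $T\to\infty$, by Proposition~\ref{erg}.

For (ii), let $\phi_j$ be the eigenphases. We first check that $\nu_N=N^{-1}\sum_j\delta_{\phi_j}$ tends to the uniform measure $\nu$. Divide $\T$ into $R$ equal intervals with indicators $\chi_i$, and write
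\[
\operatorname{Tr}U_N^t=\sum_m\sum_i\langle m|\chi_iU_N^t\chi_i|m\rangle,\qquad t\ge1 .
\]
The inner sum has modulus at most one. By Lemma~\ref{semi}, for $m=\lfloor Np\rfloor$ its modulus is asymptotically at most the measure of the set of $x$ with $\operatorname{dist}(x_t-x,\Z)\le1/R$. Since $x_t-x=tp+a\ell$ with an integer $|\ell|\le t^2$, the integral of this measure over $p$ tends to zero as $R\to\infty$. Hence $N^{-1}\operatorname{Tr}U_N^t\to0$, and $\nu_N\to\nu$.

Now fix $p$ as in Proposition~\ref{sing}, let $m=\lfloor Np\rfloor$, and put
\[
\mu_N=\sum_jp_j^m\delta_{\phi_j},\qquad
\mu_N^A=\sum_{j:\ Np_j^m\le A}p_j^m\delta_{\phi_j}.
\]
Then $\mu_N^A\le\mu_N$ and $\mu_N^A\le A\nu_N$. Along the subsequences of Lemma~\ref{semi}, $\mu_N$ tends to the spectral measure of $f_0$ under $W$, which is singular. Every limit point of $\mu_N^A$ is thus bounded both by a singular measure and by $A\nu$, and must vanish. So the mass of $\mu_N^A$ tends to zero for almost every $p$. Integration over $p$ gives (ii). $\square$

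Bounding eigenstate intensities through a smoothed spectral measure is an idea familiar from scar theory \cite{scar}. An isolated unstable orbit gives a finite enhancement for a few test states. A singular spectrum gives an unbounded enhancement for almost all of them.

\section{Classical Dynamics}\label{s:class}

\subsection{Ergodicity}

The following proof of Proposition~\ref{erg} adapts to the torus the method of Ref.~\cite{OAI}, in which a Fourier energy identity is tested on averages over long nonsingular orbit segments.

Let $\mathcal Uf=f\circ F$ and $Y=(2\pi i)^{-1}\partial_x$. Let $\Pi$ project onto the modes $e(nx+lp)$ with $l\ge l_0$. The kick commutes with $\Pi$, and the free flight sends $(n,l)$ to $(n,l+n)$. Therefore
\begin{equation}\label{B}
B(v,w):=\langle Yv,(\Pi-\mathcal U\Pi\mathcal U^{-1})w\rangle
=\sum_{(n,l)\in\Omega}|n|\,\overline{\hat v(n,l)}\,\hat w(n,l),
\end{equation}
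where $\Omega=\{l_0\le l<l_0+n\}\cup\{l_0+n\le l<l_0\}$. This form is nonnegative.

Let $f$ be invariant, with $|f|\le1$. Fix a small $\delta>0$, take $\eps\ll\delta$, and put $T=\lfloor\delta/\eps\rfloor$. Let $f_\eps$ be the convolution of $f$ in $x$ with a smooth probability density of width $\eps$. Then $\|f_\eps-f\|+\eps\|Yf_\eps\|\to0$ as $\eps\to0$. Choose a Lipschitz function $0\le\chi\le1$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and set
\[
v=f_\eps\,\chi\Bigl(\eps^{-1}\min_{1\le t\le T}d(x_t)\Bigr).
\]
The minimum is $1$-Lipschitz in $x$, and is below $2\eps$ on a set of measure at most $8\delta$. Hence $\|v-f\|+\eps\|Yv\|\le C\sqrt\delta$ for small $\eps$. Since $v$ vanishes near the cuts of $F^t$, we have $Y\mathcal U^{-t}v=\mathcal U^{-t}Yv$ for $0\le t\le T$.

Put $w=T^{-1}\sum_{t<T}\mathcal U^{-t}v$ and $b=w-\mathcal U^{-1}w=(v-\mathcal U^{-T}v)/T$. The invariance of $f$ gives
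\[
\|w-f\|\le C\sqrt\delta,\qquad \|Yw\|\le C\sqrt\delta/\eps,\qquad
\|b\|\le C\eps/\sqrt\delta,\qquad \|Yb\|\le C/\sqrt\delta .
\]
It follows from (\ref{B}) that
\[
B(w,w)=\langle b,\Pi Yw\rangle+\langle Y\mathcal U^{-1}w,\Pi b\rangle\le C,
\qquad B(w,f)=\langle Yb,\Pi f\rangle .
\]
At fixed $\delta$, $Yb$ is bounded and $b\to0$ as $\eps\to0$, so $Yb$ tends weakly to zero. We may thus choose $\eps=\eps(\delta)$ with $|B(w,f)|\le\delta$.

Now let $\delta\to0$. Then $w\to f$ in $L^2$ while $B(w,w)$ stays bounded. So $B(f,f)$ is finite, and $w\to f$ weakly for the form $B$. Consequently $B(f,f)=\lim B(w,f)=0$. As $l_0$ is arbitrary, $f$ depends only on $p$. It has the irrational period $a$, and is therefore constant. $\square$

\subsection{A complex structure for the orbits}

Time reversal folds the levels into a planar surface, on which the momentum can be made complex. The use of such holomorphic families, and the special role of genus zero, come from work on Lyapunov exponents and cylinder counts for compact flat surfaces \cite{EKZ}. We need finite-time estimates on an infinite surface, and derive them directly.

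Take closed unit discs indexed by $k\in\Z$, and write $(x,k)$ for the boundary point $u=e(x)$ of disc $k$. Glue $(x,k)$ to $(-x,k-1)$ for $0<x<\frac12$, and delete the corners $x\in S$. The function
\begin{equation}\label{w}
w=\log\frac{1+u}{1-u}-i\pi\bigl(k+\tfrac12\bigr)
\end{equation}
identifies the resulting surface $X_0$ with the plane. At $(x,k)$ its real part is $\log|\cot\pi x|$, and its imaginary part is $-\pi k$ or $-\pi(k+1)$.

For $|q|<1$, let $X_q$ be the same surface with the complex structure in which
\[
v=u+q\,e(-ka)\,\bar u
\]
is holomorphic on disc $k$. Its Beltrami coefficient is $q$ times a fixed function of modulus one. The Ahlfors--Bers theorem \cite{AB} states that such a family on the sphere has uniformizing maps, normalized at three points, whose value at each point is holomorphic in $q$.

Write $q=e(-p+i\eps)$ and $v=e(z)+q\,e(-ka)e(-z)$. Disc $k$ is then the cylinder $0\le\im z\le\eps$, $z$ mod $1$, divided by
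\begin{equation}\label{fold}
z\mapsto-(p+ka)+i\eps-z .
\end{equation}
On its boundary $z=x$, and the gluing is $z\mapsto-z$. So $|dz|$ is a flat metric on $X_q$, in which each disc has area $\eps/2$. The two fixed points of (\ref{fold}) are simple poles of $dz^2$, with cone angle $\pi$. At $q=0$ we take $u=e(z)$, and the two poles merge. Derivatives of the uniformizing map with respect to $z$ at a boundary point are also holomorphic in $q$, being locally uniform limits of difference quotients along the boundary.

Follow a straight line from $(x,k)$ with displacement $p'-p+i\eps$, where $p'$ is real. By (\ref{fold}) it ends at $(-x',k)$, with $x'=x+p'+ka$. This point is glued to $(x',k+\sigma(x'))$. Thus
\begin{quote}
\emph{the nonhorizontal geodesics of $X_q$ are the orbits of the maps $F_{p'}$, and each step has length $|p'-p+i\eps|$.}
\end{quote}
In particular the orbits of $F_p$ are vertical. Averaging over $p$ means averaging over a circle in the $q$ plane.

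\subsection{Slow spreading}

We need an upper bound corresponding to the logarithmic law observed in Refs.~\cite{KH,PZ}. Probabilities and averages refer to Lebesgue measure.

\begin{lemma}\label{slow}
Let $T\ge2$ and $\lambda\ge1$ be integers.

(a) The probability that $\max_{t\le T}|k_t|\ge\lambda$ is at most $C(\log T)(\log T/\lambda)^{1/3}$.

(b) The probability that, for some $L\le T$, we have $|k_t|\ge\lambda$ for at least half of the times $0\le t<L$ is at most $C(\log T/\lambda)^{1/3}$.
\end{lemma}

\emph{Proof.} Put $\eps=T^{-4}$ and $s=\log(1/\eps)$. We may assume that $T$ and $\lambda/s$ are large, and that $\lambda\le T$. Fix an integer $\Lambda\in[\lambda,T]$ and let $\eta=s/\Lambda$.

\emph{An area estimate.} Let $|q|\le e^{-\pi\eps}$. The half-discs of radius $\eps^2/\pi$ about $z=0$ and $z=\frac12$, taken in all the discs, join up to form two disjoint half-planes in $X_q$. Their coordinates are
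\[
w_+=-\log(\pi z)-i\pi k,\quad \re w_+>2s;\qquad
w_-=\log\bigl(\pi(\tfrac12-z)\bigr)-i\pi k,\quad \re w_-<-2s .
\]
Let $K$ be their complement. The base points $w_\pm=\pm\Lambda$ lie on the boundary of disc $0$ and do not depend on $q$. On $X_0$ they are sent to $0$ and $\infty$ by
\[
H_0=\frac{\Lambda'-w}{\Lambda'+w},\qquad \Lambda'=\log\cot e^{-\Lambda}=\Lambda+O(e^{-2\Lambda}).
\]
Let $H_q$ be the conformal embedding of $X_q$ in the sphere that takes the same values at the base points and has the same derivative $dH/dw_+$ at the first one. It depends holomorphically on $q$.

Parametrize each half-plane by $|\zeta|<1$, independently of $q$, with the base point at $\zeta=0$. On the two half-planes, respectively, expand
\[
\log(H_q/\zeta)=\sum_{i\ge0}c_i^+\zeta^i,\qquad
-\log(\zeta H_q)=\sum_{i\ge0}c_i^-\zeta^i .
\]
The function $\Delta(q)=-\re(c_0^++c_0^-)$ is harmonic, and $c_0^+$ is constant. At $q=0$ we have $|e^{c_0^\pm}|=(1+O(e^{-2\Lambda}))(\Lambda-2s)/\Lambda'$. Hence $\re c_0^+=O(\eta)$, and the mean of $\Delta$ on circles centered at zero is $O(\eta)$.

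Green's formula gives the area of $K$ in the metric $|dH_q/H_q|$, as in the classical area theorem \cite{Pom}:
\begin{equation}\label{area}
0\le\operatorname{area}K=2\pi\Delta-\pi\sum_{i\ge1}i\bigl(|c_i^+|^2+|c_i^-|^2\bigr).
\end{equation}
The set $K$ lies between the two curves $|\zeta|=1-\eta^{1/3}$. Bounding the two series on these curves by (\ref{area}) and Cauchy--Schwarz gives
\[
\bigl|\log|H_q|\bigr|\le\Psi(q):=C\bigl(\eta^{1/3}+\Delta+\eta^{-1/6}\Delta^{1/2}\bigr)\quad\text{on }K .
\]
Both $\Psi(0)$ and the circular means of $\Psi$ are $O(\eta^{1/3})$.

\emph{Boundary points move little.} A point $y=(x,k)$ with $d(x)\ge\eps$ belongs to $K$ for all these $q$. The function $f_y(q)=\log(H_q(y)/H_0(y))$ is holomorphic, vanishes at zero, and satisfies $|\re f_y|\le\Psi(q)+\Psi(0)$. Now take $q=e(-p+i\eps)$ with $p$ uniform. For any fixed $\delta>0$,
\begin{equation}\label{kolm}
\operatorname{Prob}(|f_y|>\delta)\le C\eta^{1/3},\qquad
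\operatorname{Prob}\bigl(\sup_y|f_y|>\delta\bigr)\le Cs\eta^{1/3}.
\end{equation}
The first bound is Kolmogorov's inequality \cite{Zyg}: for holomorphic $f$ with $f(0)=0$, the probability that $|f|>\delta$ on a circle about zero is at most $C/\delta$ times the mean of $|\re f|$. For the second, represent $f_y$ by the Schwarz integral of $\re f_y$ over $|q|=e^{-\pi\eps}$. The kernel has $L^1$ norm $O(s)$, and the bound on $\re f_y$ is independent of $y$.

\emph{Orbits have short images.} With probability $1-O(T\eps)$, an orbit from level zero has $d(x_t)\ge\eps$ for $0\le t\le T$. Its vertical geodesic, of length $T\eps$, then stays in $K$. The vertical steps from all points $(x,k)$ cover $X_q$ twice, and $F_p$ preserves measure. By Cauchy--Schwarz, the squared total variation of $\log H_q$ along these orbits has $x$-integral at most $2T^2\eps\operatorname{area}K$. Thus the variation is at most $\delta$, outside a set of probability $CT^2\eps$.

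Suppose that $y,y'$ are boundary points with $d\ge\eps$, whose levels lie in $[-3\Lambda,3\Lambda]$ and differ by at least $\Lambda$. The formula for $H_0$ gives $|H_0(y)/H_0(y')-1|\ge c$. Fix $\delta$ small compared with this constant. Then
\begin{equation}\label{no}
\text{no path of variation at most $\delta$ joins $y$ to $y'$ if }|f_y|,|f_{y'}|\le\delta .
\end{equation}
Taking $\Lambda=\lambda$ and using the second bound in (\ref{kolm}) proves (a).

For (b), repeat the construction with the base points at level $l$, for all $\Lambda=2^i\lambda\le T$ and $|l|\le2\Lambda$. Call $(x,p)$ \emph{bad} if $d(x)<\eps$, or if for some $\Lambda$ more than one eighth of these centers $l$ give $|f_{(x,0)}|>\delta$. By (\ref{kolm}) and Markov's inequality, the bad set has measure at most $C(s/\lambda)^{1/3}$. The exceptional sets for the variation, over all $l$ and $\Lambda$, have total measure at most $CT^3\eps=C/T$. Discard them.

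Suppose that neither $(x,p)$ nor $F^t(x,p)$ is bad, and that $\Lambda\le|k_t|<2\Lambda$. Shifting the levels by $k_t$ is equivalent to replacing $p$ by $p+k_ta$. The two points have more than $2\Lambda$ centers within distance $2\Lambda$ of both their levels, and at most $(4\Lambda+1)/4$ of those fail for one point or the other. A common good center contradicts (\ref{no}). Hence $|k_t|<\lambda$ whenever both points are good.

By the maximal ergodic theorem, the probability that some initial orbit segment is at least half bad is at most twice the measure of the bad set. This proves (b). $\square$

\subsection{Bands of periodic orbits}

A periodic point whose orbit avoids $S$ lies in a maximal horizontal interval of points with the same itinerary. We call the orbit of this interval a \emph{band}. It consists of $L$ disjoint intervals of equal length $2\kappa$, where $L$ is the period. The \emph{clearance} $\min_td(x_t)$ equals $\kappa$ on the central orbit, and is at least $\kappa/2$ on the middle halves of the intervals.

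Put $D=\kappa/L$. The band has \emph{class} $j$ if $2^{-j}\le D<2^{1-j}$, in which case $L\le2^j$. It is \emph{symmetric} if its central orbit contains a point with $x+p/2\in S$. Equivalently, the corresponding geodesic passes through a pole.

\begin{lemma}\label{ford}
Let $(x^{(i)},p_i)$, $i=1,2$, be periodic points with periods $L_i$, clearances $\kappa_i>0$ and real momenta $p_1\ne p_2$. If $x^{(1)}+\theta p_1\equiv x^{(2)}+\theta p_2$ mod $1$, with $\theta=0$ or $\frac12$, then
\[
|p_1-p_2|^2\ge\frac{\kappa_1\kappa_2}{L_1L_2}.
\]
\end{lemma}

\emph{Proof.} Suppose that $\delta=L_2(p_1-p_2)$ satisfies $|\delta|<\kappa_1$. At time $t\le L_2$ the positions differ by $(t-\theta)(p_1-p_2)$, so the itineraries agree. The first orbit therefore returns to level zero at time $L_2$, displaced by $\delta$. This displacement is smaller than the clearance, so it repeats forever. The orbit then comes within $|\delta|$ of $S$, a contradiction. Thus $|p_1-p_2|\ge\kappa_1/L_2$. Exchange the indices and multiply. $\square$

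Taking $\theta=\frac12$ and $\theta=0$ gives two consequences.
\begin{enumerate}
\item[(S1)] There are at most $C2^j$ symmetric bands of class $j$.
\item[(S2)] For fixed $x$, two distinct momenta at which $x$ lies in the middle halves of bands of classes $i$ and $j$ are at least $2^{-(i+j)/2-1}$ apart.
\end{enumerate}

For $j\ge4$, put $\lambda_j=\lceil j\sqrt{\log j}\,\rceil$. Call $(x,p)$ \emph{admissible of class $j$} if it lies in a middle half of a symmetric band of class $j$, and $|k_t|<\lambda_j$ for more than half of the times $0\le t<L$. Define
\[
a_j=2^{-j}\int_\T\#\{p\in\T:(x,p)\text{ is admissible of class }j\}\,dx .
\]
By (S2), $a_j\le C$. We need a matching lower bound on average.

\begin{lemma}\label{many}
For all large $J$, $\sum_{j\le J}a_j\ge cJ$.
\end{lemma}

\emph{Proof.} Put $\eps=2^{-J}$, $s=\log(1/\eps)$ and $n=J^7$. We construct a harmonic function of $q$ whose mean is too large to be attained without many bands.

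\emph{A finite chain.} Keep $n$ consecutive discs, with level zero in the middle. Fold each of the two free arcs by $x\mapsto\frac12-x$, and add one point $O$ for all the corners. We obtain a sphere of area $n\eps/2$ when $q=e(-p+i\eps)$. It has cone angle $2\pi n$ at $O$ and $2n+2$ poles, including the two fold points. An orbit meeting a folded arc re-enters the same disc, shifted by $\frac12$. The definition of bands and Lemma~\ref{ford} apply to this modified motion. A band whose central orbit meets a fold point also counts as symmetric.

Shift $w$ in (\ref{w}) by a multiple of $i\pi$ so that $-n\pi<\im w<0$. At $q=0$ the sphere is uniformized by $\xi=2\cosh(w/n)$, and
\[
dz^2=\frac{n^2}{\pi^2}\,\frac{d\xi^2}{P_0(\xi)},\qquad P_0=16\sinh^2(w/n)\cosh^2w .
\]
Here $P_0$ is a monic polynomial in $\xi$ of degree $2n+2$.

For general $q$, choose uniformizing maps $\xi$, holomorphic in $q$, with $\xi(O)=\infty$. Then $dz^2=\Gamma(q)\,d\xi^2/P_q(\xi)$, where $P_q$ is monic and its roots $\alpha_i$ are the poles. Cauchy's formula on the curves $|u|=\text{const}$ shows that $\xi$ is jointly holomorphic in $(q,v)$. The poles in disc $k$ are at $v^2=4q\,e(-ka)$, so the coefficients of $P_q$ are holomorphic in $q$. So is $\Gamma$, as evaluation at a boundary point shows, and $\Gamma$ has no zeros. Rescaling $\xi$ makes $\Gamma=n^2/\pi^2$. Set
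\[
V=\log|dz/d\xi|=\log(n/\pi)-\tfrac12\sum_i\log|\xi-\alpha_i| .
\]
At a fixed boundary point $y=(x,0)$, this is harmonic in $q$. At $q=0$ it is at least $-2\bigl|\log|\cot\pi x|\bigr|-C$. Hence, on $q=e(-p+i\eps)$,
\begin{equation}\label{mean}
\langle V(y)\rangle\ge-C,
\end{equation}
where brackets denote the average over $x$ and $p$.

\emph{Three geometric quantities.} Let $r$ be the smaller of $\sqrt\eps$ and half the length of the shortest geodesic loop at $O$. A geodesic that meets a pole is understood to turn back. Then $r\ge\eps/2$, and the $r$-ball about $O$ is an embedded cone with no poles.

Horizontal loops have length at least $\frac12$. Any other loop of length at most $2\rho$ crosses $t\le2\rho/\eps$ discs, and forces $\operatorname{dist}(tp+a\ell,\frac12\Z)\le2\rho$ for some integer $|\ell|\le nt$. Summing over $t$ and $\ell$ gives $\operatorname{Prob}(r\le\rho)\le Cn\rho^3/\eps^2$ for $\rho<\sqrt\eps$. Therefore
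\begin{equation}\label{sys}
\langle\log(1/r)\rangle\le\tfrac23s+C\log n .
\end{equation}

Let $\delta_y$ be the flat distance from $y$ to the nearest pole or to $O$. The total angle at these points is $O(n)$. A straight segment of length at most $\delta$ from one of them can end on a disc boundary at $O(1+\delta/\eps)$ different heights. Thus $\operatorname{Prob}(\delta_y\le\delta)\le Cn\delta(1+\delta/\eps)$, and
\begin{equation}\label{near}
\langle\log^+(\sqrt\eps/\delta_y)\rangle\le C\log n .
\end{equation}

Finally, a symmetric band at momentum $p'$ appears on the sphere as a flat cylinder, closed at one end by a segment joining two poles. Its circumference is $L|p'-p+i\eps|$ and its area is $\kappa L\eps$. Its modulus is therefore $D\eps/((p-p')^2+\eps^2)$. Let
\[
\Sigma(y)=\sum_{p'}\frac{D\eps}{(p-p')^2+\eps^2},
\]
summed over the real $p'$ for which $y$ lies in a symmetric band with $D\ge\eps$. We claim that
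\begin{equation}\label{key}
V(y)\le-\tfrac32s+2\log(1/r)+\log^+(\sqrt\eps/\delta_y)+C\Sigma(y)+C\log n .
\end{equation}

\emph{Proof of (\ref{key}).} On the cone at $O$, introduce $Z$ by $\pi z=\pm Z^{-n}$. The map $\xi=Z+O(1)$ is univalent for $|Z|>R=(\pi r)^{-1/n}$, and $1\le R\le e$. L\"owner's distortion theorem for such maps \cite{Pom} states that
\[
1-R^2/|Z|^2\le|d\xi/dZ|\le(1-R^2/|Z|^2)^{-1}.
\]
If $y$ lies in $|Z|>R(1+1/n)$, this gives $V(y)\le\log r+C\log n$. That implies (\ref{key}), since $r\le\sqrt\eps$. Assume from now on that $y$ is not in this region.

On the curve $|Z|=R(1+2/n)$, the distortion bound gives $V\ge\log r-C$. As $V$ is superharmonic in $\xi$, the same holds in the bounded region enclosed by its image. By Koebe's quarter theorem and the distortion bound, the image curve is at distance at least $c/n^2$ from $\xi(y)$. Put $\rho_*=n^{-3}$, and let $\bar V(\rho)$ be the mean of $V$ on the circle of radius $\rho$ about $\xi(y)$. Then
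\begin{equation}\label{low}
\bar V(\rho_*)\ge\log r-C .
\end{equation}

Order the roots by their distances $\rho_1\le\rho_2\le\cdots$ from $\xi(y)$, and put $u_i=\log^+(\rho_*/\rho_i)$. Jensen's formula gives
\[
V(y)=\bar V(\rho_*)+\tfrac12\sum_iu_i,\qquad
\bar V(\rho_*e^{-u_2})=\bar V(\rho_*)+u_2+\tfrac12\sum_{i\ge3}u_i .
\]
By convexity and the monotonicity of $\bar V$, the disc of radius $\rho$ has flat area at least $\pi\rho^2e^{2\bar V(\rho)}$. This cannot exceed $n\eps/2$. Taking $\rho=\rho_*e^{-u_2}$ yields
\[
\bar V(\rho_*)+\tfrac12\sum_{i\ge3}u_i\le-\tfrac12s+C\log n .
\]
Together with (\ref{low}), this shows that
\begin{equation}\label{two}
V(y)\le-\tfrac12s+\tfrac12(u_1+u_2)+C\log n,\qquad
u_3\le-s+2\log(1/r)+C\log n .
\end{equation}
It remains to bound the gaps $u_1-u_2$ and $u_2-u_3$.

If $u_1-u_2>2\log n$, the factors of $P_q$ other than $\xi-\alpha_1$ have a nearly constant product on the segment from $\xi(y)$ to $\alpha_1$. Its flat length is therefore at most $C\rho_1e^{V(y)}$. Comparing this with $\delta_y$ and using (\ref{two}), we obtain in all cases
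\begin{equation}\label{gap1}
\tfrac12(u_1-u_2)\le\log^+(\sqrt\eps/\delta_y)+C\log n .
\end{equation}

If $u_2-u_3>10\log n$, consider the annulus $n^2\rho_2<|\xi-\xi(y)|<\rho_3/n^2$. There the derivative of $z$ with respect to $\log(\xi-\xi(y))$ is single-valued, and is constant up to a factor $1+O(1/n)$. Thus $z$ is injective on the logarithmic strip, and its image contains a straight strip parallel to the period of $z$. This gives a flat cylinder of modulus at least $c(u_2-u_3)\ge1$, which surrounds $y$ and exactly two poles.

Extend the cylinder inward until it meets a singular point. Its inner boundary consists of segments between poles, and a pole emits only one segment in a given direction. The boundary must therefore be a segment joining the two poles, which closes up the disc. Hence $y$ lies in the extended cylinder. It is not horizontal, since horizontal cylinders have modulus at most $\eps/2$. So it belongs to a symmetric band, and modulus at least one implies $D\ge\eps$. We conclude that
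\begin{equation}\label{gap2}
u_2-u_3\le C\Sigma(y)+C\log n .
\end{equation}
Equations (\ref{two})--(\ref{gap2}) prove (\ref{key}).

\emph{Counting the bands.} Average (\ref{key}) and use (\ref{mean})--(\ref{near}). Since $-\frac32+\frac43=-\frac16$, we get $\langle\Sigma\rangle\ge cs$. Each momentum $p'$ mod $1$ contributes $\pi D$ to the $p$-average of $\Sigma$. The middle halves carry half of the length of each interval. Consequently
\[
\sum_{j\le J}a_j'\ge cJ,
\]
where $a_j'$ is defined like $a_j$, but for the modified motion and with no condition on $k_t$.

Around each momentum $p'$ counted in $a_j'$, take the window $|p-p'|<2^{-j-2}$. By (S2) these windows are disjoint for fixed $x$. In each of them, $(x,p)$ follows the itinerary of $(x,p')$ for a full period $L\le2^j$. By Lemma~\ref{slow}(a), the bands that reach an end of the chain contribute at most $Cs(s/n)^{1/3}=O(1/J)$ to $a_j'$. All other bands are bands of $F$. By Lemma~\ref{slow}(b), their points that fail the condition on $k_t$ contribute at most $C(\log j)^{-1/6}$. The total loss over $j\le J$ is $o(J)$. $\square$

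\section{Trapping and the Singular Spectrum}\label{s:trap}

We now prove Proposition~\ref{sing}. The trapping depth at class $j\ge4$ will be $M_j=j\log j$. It is chosen so that
\begin{equation}\label{sums}
\sum_j\frac1{M_j}=\infty,\qquad\sum_j\frac{\lambda_j}{M_j^2}<\infty .
\end{equation}

\subsection{Deep trapping recurs}

Let $E_j$ be the set of $(x,p)$ such that $|p-p'|\le2^{-j}/M_j$ for some admissible $(x,p')$ of class $j$. Let $E$ consist of the points lying in infinitely many $E_j$. We show that $E$ has positive measure by Sullivan's argument for Khintchine's theorem \cite{Sul}.

By (S2), $|E_j|=2a_j/M_j\le C/M_j$. Lemma~\ref{many} and partial summation give
\[
\sum_{j\le J}|E_j|\ge c\sum_{j\le J}\frac1{M_j}-C .
\]
Fix $x$ and $i<j$. The centers of the class $j$ windows are at least $2^{-j-1}$ from one another, and from the center of any class $i$ window. A class $i$ window of length $h$ therefore meets at most $Ch2^j$ windows of class $j$. It follows that
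\[
|E_i\cap E_j|\le C|E_i|/M_j\le C/(M_iM_j).
\]
The Kochen--Stone inequality \cite{KS} states that, when $\sum|E_j|$ diverges,
\[
|E|\ge\limsup_{J\to\infty}\frac{\bigl(\sum_{j\le J}|E_j|\bigr)^2}{\sum_{i,j\le J}|E_i\cap E_j|}.
\]
Hence $|E|>0$.

\subsection{Trapping excludes absolutely continuous spectrum}

A \emph{site} of class $j$ is a band of that class together with a momentum $p'$ at which it has admissible points. Two sites of the same band differ by fewer than $2\lambda_j$ levels, because two majorities of its $L$ intervals must overlap. By (S1) there are thus at most $C\lambda_j2^j$ sites of class $j$.

Say that a site is \emph{near} $p$ if $|p-p'|\le2^{-j}/M_j$. Integrating over $p$ and using (\ref{sums}) shows that, for almost every $p$,
\begin{equation}\label{finite}
\sum_{\text{sites near }p}\frac1{M_j}<\infty .
\end{equation}
Fix such a $p$, and arbitrary phases in (\ref{W}). Let $g$ be a vector whose spectral measure under $W$ has a density bounded by $A$.

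Consider a site near $p$, and write $M=M_j$. Let $I_1,I_2,\dots$ be the intervals of the band at momentum $p'$, regarded as subsets of level zero. Let $\tau_i$ be the tent function of height one supported on the middle half of $I_i$. Under $F_p$, this support follows the band for one period and returns translated by
\[
\delta=L(p-p'),\qquad|\delta|\le\kappa/M .
\]

The phase acquired is the same at all points of all these supports. Indeed, let $x_t^*$ be the central periodic orbit. Along the way $G$ is linear, with slope $k_t-k_{t-1}$, and $k_L=0$. Summation by parts gives
\[
\sum_{t=1}^LG(x_t)=\sum_{t=1}^LG(x_t^*)-(p-p')\sum_{t=0}^{L-1}k_t .
\]
Both sums on the right, and the product $\prod_{t<L}\gamma_{k_t}$, run over a full period. They do not depend on which interval at level zero is the starting point. Calling the common phase $\omega$, we obtain for every linear combination $f$ of the $\tau_i$
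\[
\|(W^L-\omega)f\|\le|\delta|\,\|\partial_xf\|\le C\|f\|/M .
\]

Put $\mathcal R=(|W^L-\omega|^2+M^{-2})^{1/2}$. Then $\|\mathcal Rf\|\le C\|f\|/M$, while
\[
\|\mathcal R^{-1}g\|^2\le A\int_0^1\frac{d\vartheta}{|e(L\vartheta)-\omega|^2+M^{-2}}\le CAM .
\]
Thus $|\langle g,f\rangle|^2\le CA\|f\|^2/M$. The $\tau_i$ have disjoint supports, so maximizing over $f$ gives
\begin{equation}\label{bessel}
\sum_i|I_i|\,|\bar g_i|^2\le\frac{CA}{M_j},\qquad
\bar g_i=\frac{\int g(x,0)\tau_i(x)\,dx}{\int\tau_i(x)\,dx}.
\end{equation}

Sum (\ref{bessel}) over all sites near $p$. By (\ref{finite}), for almost every $x$ the sum of $|\bar g_i|^2$ over all the intervals containing $x$ is finite. If $(x,p)\in E$, there are infinitely many such intervals, with classes tending to infinity.

Their lengths tend to zero. More than $L/2$ disjoint intervals of the band lie on fewer than $2\lambda_j$ levels, so $\kappa L\le2\lambda_j$ and $\kappa^2=\kappa LD\le4\lambda_j2^{-j}$. At a Lebesgue point of $g(\cdot,0)$, the averages $\bar g_i$ therefore converge to $g(x,0)$. Since they are square summable, $g(x,0)=0$.

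Vectors of bounded spectral density are dense in the absolutely continuous subspace $\mathcal H_{\rm ac}$ of $W$. Every vector in $\mathcal H_{\rm ac}$ consequently vanishes at almost every $(x,0)$ with $(x,p)\in E$. For almost every $p$, condition (\ref{finite}) holds at all the momenta $p+ka$. Relabeling the levels then gives the same conclusion at the points $(x,k)$ with $(x,p+ka)\in E$.

The subspace $\mathcal H_{\rm ac}$ is invariant under $W$, and $|Wg|\circ F_p=|g|$. Its vectors must therefore vanish at almost every point whose orbit meets this set. Since $|E|>0$ and $F$ is ergodic, for almost every $p$ this includes almost all of $\T\times\Z$. Thus $\mathcal H_{\rm ac}=\{0\}$. The excluded null set of momenta does not depend on the phases. This proves Proposition~\ref{sing}, and with it Theorem~\ref{main}. $\square$

\section{Conclusion}

The sawtooth map is weakly but not strongly quantum ergodic at every irrational kick strength. The failure is a property of almost all individual eigenstates, and it holds along the full sequence of dimensions. These states look uniform to every classical observable, while their probability collects on a vanishing fraction of the momentum basis.

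The proof also identifies the part played by slow spreading, which Kaplan and Heller suggested as the cause. Periodic bands supply the trapping, and the logarithmic bound keeps each band from being diluted over too many momenta. The margin is narrow: no increasing sequence $M_j$ would satisfy both conditions in (\ref{sums}) if $\lambda_j$ grew like $j^{1+\delta}$.

Our argument gives no rate for $A_N$ and allows $o(N)$ exceptional states. It neither confirms nor refutes the fitted law $\sqrt N/\log N$ for the mean inverse participation ratio. It also does not decide whether the state-to-state transport statistic of Ref.~\cite{KH} stays bounded, and it does not treat the tilted billiard.

\end{document}
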